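\documentclass{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theoremO}{Theorem}
\newtheorem{corollaryO}[theoremO]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cube}{\mathbf{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}
\newcommand{\oshape}{\mathscr{H}\!om}
\newcommand{\shape}{\mathscr{S}\!hape}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\title[Shortest paths and topology of the space of shapes]{Shortest paths and topology of the space of shapes of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

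\begin{document}

\begin{abstract}
We study the space of similarity classes of convex bodies in $\R^n$, with the area distance of Debin and Fillastre. Every non-empty open subset contains two points joined by continuum many shortest paths. So the curvature is nowhere bounded from above, which answers their question about local non-positive curvature. We also find the order of the metric entropy, and infinite dimensional hyperbolic subsets through every point.

We then prove that this space, together with its point at infinity, is a Hilbert cube if and only if $n\geq3$. It follows that the space of non-negatively curved $2$-spheres is topologically homogeneous. The same argument shows that the Banach--Mazur compactum is a Hilbert cube for $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

For $n\geq 2$, let $\oshape^{n*}$ be the set of convex bodies of $\R^n$, other than points and segments, up to translations and positive scalings. Debin and Fillastre \cite{DF} used the second intrinsic volume to define a distance on it, the \emph{area distance}. They proved that the resulting space is proper, has infinite Hausdorff dimension, and is isometric to a convex subset of the infinite dimensional hyperbolic space $\mathbb H^\infty$.

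For the space of shapes $\shape^{n*}=\oshape^{n*}/O(n)$, their result \cite[Theorem~3]{DF} is the following. The space is proper and geodesic, it has curvature $\geq-1$ and one point at infinity, and it contains totally geodesic hyperbolic triangles. An explicit pair of plane shapes is joined by two shortest paths, so the curvature is not globally non-positive. They left open whether it is locally non-positive. The construction has since been extended to convex bodies in Hilbert space by Long \cite{Lo}, and applied to representations of $PSL_2(\R)$ by Fillastre, Long and Xu \cite{FLX}. As far as we know, the question has remained open. Our first result answers it, and sharpens the other metric statements.

\begin{theoremO}\label{metric}
Let $n\geq2$ and let $U$ be a non-empty open subset of $\shape^{n*}$.
\begin{enumerate}
\item There are two points of $U$ joined by continuum many shortest paths, all contained in $U$. In particular, no point of $\shape^{n*}$ has a neighborhood with curvature bounded from above.
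\item Every point of $U$ belongs to a subset of $\shape^{n*}$ isometric to an infinite dimensional closed convex subset of $\mathbb H^\infty$. In particular, the lower curvature bound $-1$ is optimal on $U$.
\item Suppose that $U$ is bounded, and let $\mathcal N(\e)$ be the least number of balls of radius $\e$ needed to cover it. There are $c,C>0$ such that, for small $\e$,
\[c\,\e^{-(n-1)}\leq\log\mathcal N(\e)\leq C\,\e^{-(n-1)}~.\]
\end{enumerate}
\end{theoremO}

By (3), the bi-Lipschitz type of any open set determines $n$. The topology retains much less. Let $\cube=[0,1]^{\mathbb N}$ be the Hilbert cube.

\begin{theoremO}\label{topo}
The one-point compactification of $\shape^{n*}$ is homeomorphic to $\cube$ if and only if $n\geq3$. Thus, for all $n\geq3$, $\shape^{n*}$ is homeomorphic to $\cube$ minus a point.
\end{theoremO}

We will prove both theorems for every quotient of $\oshape^{n*}$ by a closed subgroup $G$ of $O(n)$, endowed with the quotient distance. This includes $\oshape^{n*}$ itself and the space of oriented shapes. We compactify such a quotient by adding the classes of segments, with the topology coming from the Hausdorff distance.

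\begin{theoremO}\label{general}
Let $G$ be a closed subgroup of $O(n)$, $n\geq2$. Assertions (2) and (3) of Theorem~\ref{metric} hold for $\oshape^{n*}/G$, and assertion (1) holds for every $U$ if and only if $G$ is infinite. The compactification of $\oshape^{n*}/G$ is homeomorphic to $\cube$ if and only if $n\geq3$ or $G$ is finite.
\end{theoremO}

Orbit spaces of convex bodies have a long history in infinite dimensional topology, centered on the Banach--Mazur compactum $BM(n)$ of isometry classes of $n$-dimensional real normed spaces. Whether $BM(n)$ is a Hilbert cube is a question of Pe\l czy\'nski, see \cite{We}. Ageev and Bogatyi \cite{AB} and Antonyan \cite{An1} showed that $BM(2)$ is not, by an obstruction which goes back to Toru\'nczyk and West \cite{TW}. The negative part of Theorem~\ref{topo} comes from the same obstruction. For $BM(n)$ and related spaces, it is known that one gets a Hilbert cube manifold after removing the Euclidean ball, and that quotients by groups which are not transitive on the sphere are Hilbert cubes \cite{An2,AJ}. See \cite{Be2} for congruence classes of convex bodies. What is new here is the description at the ball for transitive groups.

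\begin{corollaryO}\label{cor}
\begin{enumerate}
\item The space of isometry classes of intrinsic metrics of non-negative curvature on the $2$-sphere, with the Gromov--Hausdorff topology, is homeomorphic to $(\cube\setminus\{\mathrm{point}\})\times\R$. In particular it is topologically homogeneous.
\item For $n\geq3$, $BM(n)$ is homeomorphic to $\cube$.
\end{enumerate}
\end{corollaryO}

The first assertion answers a question of Belegradek \cite[\S1]{Be1}.

\bigbreak

Shortest paths between two shapes come from the rotations which best superpose them. To produce many of those, we add rapid oscillations, in opposite phases, to two copies of a support function. Such perturbations are familiar from convex integration. Here convexity limits their amplitude, and the point is that the available amplitude is always sufficient (Lemma~\ref{strict}). An iteration then yields a Cantor set of optimal rotations. Theorem~\ref{topo} relies on Toru\'nczyk's characterization of $\cube$, and on an idea from Oliver's work on the Conner conjecture \cite{Ol,LMM}: one may replace $G$ by the normalizer of a maximal torus. This normalizer is never transitive on the sphere when $n\geq3$.

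\section{The area distance and its quotients}

\subsection{Support functions}

Integrals over $\Sp$ are taken for the invariant probability measure. Let $W\subset H^1(\Sp)$ be the closed span of the spherical harmonics of degree at least $2$, let $\Pi$ be the $L^2$ projection onto $W$, and let $W_\ell$ be the span of the harmonics of degrees $2,\dots,\ell$. The form
\[(f,f')=\int\big(\langle\nabla f,\nabla f'\rangle-(n-1)ff'\big)\]
is $O(n)$-invariant, and harmonics of different degrees are orthogonal for it. On $W$ it defines a norm $\|\cdot\|$ equivalent to the $H^1$ norm.

Let $X$ be the set of support functions which belong to $1+W$. Every convex body other than a point has exactly one homothetic copy with support function in $X$, and the constant $1$ represents the ball. The set $X$ is convex, and compact for the uniform norm \cite{Sch}. Let $X^*$ be the complement in $X$ of the support functions of segments. By \cite[\S2]{DF}, $\oshape^{n*}$ is $X^*$ with the distance
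\begin{equation}\label{klein}
\cosh d(1+f,1+f')=\frac{n-1-(f,f')}{\sqrt{(n-1-\|f\|^2)(n-1-\|f'\|^2)}}~.
\end{equation}
It is a closed convex subset of the Klein model of $\mathbb H^\infty$, and $d$ induces the uniform topology. On $d$-bounded sets, $d$ is bi-Lipschitz equivalent to the distance given by $\|\cdot\|$.

From now on, $G$ is a closed subgroup of $O(n)$, with Lie algebra $\g$. The distance between the classes of $h$ and $h'$ in $X^*/G$ is $\min_{g\in G}d(h,h'\circ g)$. The compactification in Theorem~\ref{general} is $X/G$.

For a $C^2$ function $h$ on the sphere, we set $A_h=\nabla^2h+h\,\Id$. If $h\in1+W$ and $A_h>0$, then $h\in X^*$. We use an $O(n)$-invariant $C^2$ norm such that $|A_h|\leq\|h\|_{C^2}$. The next two facts are standard.

\begin{fact}\label{smooth}
For every $\e>0$ there are $\ell\geq4$, $\eta>0$ and a continuous $O(n)$-equivariant map $T:X\to X\cap(1+W_\ell)$ such that $\|Th-h\|_\infty<\e$ and $A_{Th}\geq\eta$ for all $h\in X$. A degree which is absent from the harmonic expansion of $h$ is absent from that of $Th$.
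\end{fact}

\begin{proof}
Let $\rho_j$ be the probability density on $O(n)$ proportional to $(n+\tr g)^j$, and let $T_jh=\int_{O(n)}(h\circ g)\rho_j(g)\,dg$. The operator $T_j$ preserves $X$ and commutes with $O(n)$. It tends to the identity uniformly on $X$, as $X$ is equicontinuous. For a fixed $u\in\Sp$, the function
\[k\mapsto T_jh(ku)=\int_{O(n)} h(gu)\rho_j(gk^{-1})\,dg\]
is a polynomial of degree at most $j$ in the entries of $k\in O(n)$. So $T_j$ has finite rank, and its range is a finite sum of spaces of harmonics. Take $Th=(1-\eta)T_jh+\eta$, with $j$ large and $\eta$ small.
\end{proof}

\begin{fact}\label{free}
For $\ell\geq3$, the functions with trivial stabilizer in $O(n)$ form an open dense subset of $W_\ell$. The same holds in the space of polynomials on $\Sp$ of degree at most $\ell$ and with zero mean.
\end{fact}

\begin{proof}
By the principal orbit theorem \cite[IV.3]{Bre}, one example is enough. Consider $\Pi(\sum_i ix_i^2+\sum_ix_i^3)$. An isometry preserving its even part is diagonal. Its odd part is $\sum_i(x_i^3-\frac3{n+2}x_i)$, which is not preserved by any non-trivial change of signs.
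\end{proof}

So every non-empty open subset of $X^*/G$ contains the class of a polynomial $h$ with $A_h>0$ and with trivial stabilizer.

\subsection{Hyperbolic subsets}

Let us prove assertion (2) for $X^*/G$. Given $h\in X^*$, choose for each $k\geq2$ a harmonic $Y_k$ of degree $k$ and norm one, such that the component of $h$ in degree $k$ is a non-negative multiple of $Y_k$. The set
\[\mathcal C=\Big\{1+\sum_kt_kY_k\in X^*~\Big|~t_k\geq0\text{ for all }k\Big\}\]
is closed and convex. It contains $h$, and it contains $1+\e_kY_k$ for small enough $\e_k>0$, so it is infinite dimensional. If $1+f$ and $1+f'$ are in $\mathcal C$ and $g\in G$, then
\[(f,f'\circ g)=\sum_kt_kt'_k\,(Y_k,Y_k\circ g)\leq\sum_kt_kt'_k=(f,f')~.\]
By \eqref{klein}, the projection of $\mathcal C$ to $X^*/G$ preserves distances.

\subsection{Metric entropy}

Let us prove assertion (3) for $X^*/G$. As $G$ fixes the ball, the preimage of $U$ is bounded, so we may use $\|\cdot\|$ in place of $d$.

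For $h\in X$, the distribution $\mu_h=\Delta h+(n-1)h$ is a positive measure of mass $n-1$. Hence
\begin{equation}\label{holder}
\|h-h'\|^2=-\int(h-h')\,d(\mu_h-\mu_{h'})\leq2(n-1)\|h-h'\|_\infty~.
\end{equation}
By a theorem of Bronshtein \cite{Br}, $X$ is covered by $\exp(C\delta^{-(n-1)/2})$ sets of diameter at most $\delta$ for the uniform norm. Taking $\delta$ of order $\e^2$ gives the upper bound.

For the lower bound we use the classical construction with disjoint caps. Take a smooth $h$ with $A_h>0$ whose class is in $U$. Take $M\geq c\e^{1-n}$ disjoint caps of radius $\e$, with centers $u_j$, and let $b_j=\eta\e^2\chi(\operatorname{dist}(\cdot,u_j)/\e)$. Here $\chi$ is a fixed smooth function, equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$. If $\eta>0$ is small, independently of $\e$, all the functions
\[h_S=h+\Pi\sum_{j\in S}b_j~,\qquad S\subset\{1,\dots,M\}~,\]
belong to $X^*$ and project into $U$. Since $\|\Pi b\|^2\geq(b,b)$ for all $b$, for small $\e$ we have
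\[\|h_S-h_{S'}\|^2\geq\sum_{j\in S\triangle S'}(b_j,b_j)\geq c\,\e^{n+1}|S\triangle S'|~.\]
The Gilbert--Varshamov bound gives $e^{cM}$ subsets whose pairwise symmetric differences have at least $M/4$ elements. The corresponding functions are $c\e$-separated.

The elements of $X$ are uniformly Lipschitz, so by \eqref{holder} any orbit is covered by $Cr^{-2\dim G}$ balls of radius $r\leq1$. Therefore, if $c'$ is small, a ball of radius $c'\e$ in the quotient contains the classes of at most $C\e^{-2\dim G}$ of our functions. The lower bound follows.

\section{Shortest paths in the space of shapes}

If $G$ is finite, then $X^*/G$ is locally isometric to $X^*$ near any point with trivial stabilizer, and assertion (1) fails there. In this section we assume that $G$ is infinite, that is, $\g\neq0$.

\subsection{Optimal rotations}

To a pair $f_1,f_2\in W$ we associate the function
\[E:G\to\R~,\qquad E(g)=-(f_1,f_2\circ g)~.\]
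A \emph{minimizer} of the pair is a point where $E$ attains its global minimum. Suppose that $h_i=1+f_i$ belongs to $X^*$ for $i=1,2$. By \eqref{klein}, a minimizer $g$ realizes the distance between the two orbits. So the segment from $h_1$ to $h_2\circ g$ projects to a shortest path of $X^*/G$.

\begin{lemma}\label{distinct}
If $h_1$ and $h_2$ have trivial stabilizers, then distinct minimizers give distinct shortest paths.
\end{lemma}

\begin{proof}
If the orbits coincide, there is only one minimizer. Otherwise, let $g$ and $g'$ give the same path. By \eqref{klein}, the points $m=\frac12(h_1+h_2\circ g)$ and $m'=\frac12(h_1+h_2\circ g')$ are at the same distance from $h_1$. So $m=m'\circ k$ for some $k\in G$. The length of the broken line with vertices $h_1$, $m$, $h_2\circ g'k$ is the distance between the orbits. Hence this line is a segment, and $h_2\circ g'k=h_2\circ g$. Now $m=m'\circ k$ gives $h_1\circ k=h_1$. So $k=\Id$ and $g=g'$.
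\end{proof}

\subsection{A strict inequality}

We fix a polynomial $h=1+f\in X^*$ with trivial stabilizer and with $A:=A_h>0$. For $\Omega\in\g$, we denote by $\partial_\Omega$ the derivative along the vector field $u\mapsto\Omega u$ of the sphere.

\begin{lemma}\label{strict}
If $\Omega\neq0$, then $\|\partial_\Omega h\|^2<\int|A\Omega u|^2$.
\end{lemma}

\begin{proof}
Extend $h$ one-homogeneously, and let $p=Dh$ be its Euclidean gradient. We also write $A$ for $D^2h$; at $u\in\Sp$ it vanishes on $u$ and equals $A_h$ on $u^\perp$. The function $\varphi(x)=\langle p,\Omega x\rangle$ is the one-homogeneous extension of $\partial_\Omega h$, and $D\varphi=A\Omega x-\Omega p$.

As $\tr(\Omega A)=0$, the field $\varphi\,\Omega p$ has divergence $\langle D\varphi,\Omega p\rangle$. Its normal component on the sphere is $-\varphi^2$. The divergence theorem on the unit ball gives $\int\langle D\varphi,\Omega p\rangle=-n\int\varphi^2$. Hence
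\[\|\partial_\Omega h\|^2=\int\big(|D\varphi|^2-n\varphi^2\big)=\int\langle D\varphi,D\varphi+\Omega p\rangle=\int|A\Omega u|^2-\int\langle A\Omega u,\Omega p\rangle~.\]
It remains to see that the last integral is positive. For $n=2$ it is a positive multiple of $\int h(h+h'')$, hence of the area of the body. For $n\geq3$ it is a positive multiple of the flux through $\Sp$ of the field $Z=\Omega^TA\Omega p$. This field is homogeneous of degree $-1$, so its flux through a small sphere around the origin tends to zero. Since $D^3h$ is symmetric and $\Omega$ is skew-symmetric,
\[\operatorname{div}Z=\tr(\Omega^TA\Omega A)=|A^{1/2}\Omega A^{1/2}|^2~,\]
with the Hilbert--Schmidt norm. This is non-negative, and it is positive at any $u$ orthogonal to a plane on which the $2$-form $\Omega$ does not vanish.
\end{proof}

\begin{lemma}\label{phase}
There are a smooth function $a\geq0$ and a polynomial $w$ on $\Sp$ with the following properties.
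\begin{enumerate}
\item $w$ has zero mean and trivial stabilizer, and $\int w^3\neq0$.
\item $A-a\,dw\otimes dw$ is everywhere positive definite.
\item Let $\sigma$ be the measure with density $a^2|\nabla w|^2$. The quadratic form
\[q(\Omega)=\int(\partial_\Omega w)^2\,d\sigma\]
is positive definite on $\g$, and $q(\Omega_0)>\|\partial_{\Omega_0}h\|^2$ for some $\Omega_0\in\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any $\Omega_0\neq0$ in $\g$. By Lemma~\ref{strict}, there is $\theta<1$ with $\theta\int|A\Omega_0u|^2>\|\partial_{\Omega_0}h\|^2$. Let $u_0$ be a point where $v=\Omega_0u_0\neq0$, and let $\zeta=Av/\sqrt{\langle Av,v\rangle}$. At $u_0$, we have $\zeta\otimes\zeta\leq A$ by the Cauchy--Schwarz inequality, and $|\zeta|^2\langle\zeta,v\rangle^2=|Av|^2$. So if $\theta^{1/4}<s<1$, the function $w=s\langle\zeta,\cdot\rangle$ satisfies
\[dw\otimes dw<A~,\qquad|\nabla w|^2(\partial_{\Omega_0}w)^2>\theta\,|A\Omega_0u|^2\]
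on every small closed cap centered at $u_0$. By the Vitali covering theorem, finitely many disjoint such caps cover the sphere up to a set of arbitrarily small measure. Extend the functions given on these caps to a smooth function $w$. Let $0\leq a\leq1$ be smooth, supported in the caps, and equal to $1$ outside a set of small measure. Then (2) and the inequality in (3) hold.

These two conditions are $C^1$-open in $w$, and are not affected by adding a constant. By Fact~\ref{free}, and because $\int w^3$ is a non-zero cubic form on the polynomials of large degree and zero mean, we can replace $w$ by a polynomial satisfying (1). Then $\partial_\Omega w$ is a non-zero polynomial for $\Omega\neq0$, so $q(\Omega)>0$.
\end{proof}

We fix $a$, $w$, $\sigma$ and $q$ until the end of the section. Let $g$ be a minimizer of a smooth pair, and let $H(\Omega)=\frac{d^2}{ds^2}\big|_{s=0}E(ge^{s\Omega})$ be the Hessian of $E$ at $g$. The \emph{stiffness} of $g$ is
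\[t=\min_{\Omega\neq0}\frac{H(\Omega)}{q(\Omega)}\geq0~.\]
Thus $H-tq$ is non-negative and degenerate. For the pair $(f,f)$ we have $E(g)-E(\Id)=\frac12\|h\circ g-h\|^2$ and $H(\Omega)=\|\partial_\Omega h\|^2$. So Lemma~\ref{phase} says that its unique minimizer has stiffness less than $1$.

\subsection{Oscillations}

A \emph{profile} is a smooth, even, $2\pi$-periodic function with zero mean. For profiles $\phi,\psi$ and a parameter $\lambda\geq1$, we set
\[\xi_\phi=\lambda^{-2}\,\Pi\big(a\,\phi(\lambda w)\big)~,\qquad\Gamma_{\phi,\psi}(s)=\frac1{2\pi}\int_0^{2\pi}\phi'(\tau)\psi'(\tau+s)\,d\tau~.\]
The part removed by $\Pi$ is $O(\lambda^{-2})$ in every $C^k$ norm. So the derivatives of order $k$ of $\xi_\phi$ are $O(\lambda^{k-2})$, and
\begin{equation}\label{hess}
A_{\xi_\phi}=a\,\phi''(\lambda w)\,dw\otimes dw+O(\lambda^{-1})~,\qquad\|\xi_\phi\|_{C^2}\leq C\|\phi\|_{C^2}~,
\end{equation}
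where $C$ depends only on $a$ and $w$.

\begin{lemma}\label{osc}
The functions $J_\lambda(g)=\lambda^2(\xi_\phi,\xi_\psi\circ g)$ are uniformly bounded on $G$. As $\lambda\to\infty$:
\begin{enumerate}
\item $J_\lambda(e^{\Omega/\lambda})\to\int\Gamma_{\phi,\psi}(\partial_\Omega w)\,d\sigma$, smoothly on compact subsets of $\g$;
\item $J_\lambda(g_\lambda)\to0$ whenever $\lambda|g_\lambda-\Id|\to\infty$;
\item for every smooth $f'$, the function $g\mapsto\lambda^2(f',\xi_\phi\circ g)$ tends to $0$ in $C^\infty(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the space of polynomials with zero mean and degree at most that of $w$. Then
\begin{equation}\label{RL}
\int b\,e^{iP}\to0\quad\text{as }P\to\infty\text{ in }V~,
\end{equation}
uniformly for $b$ in a compact subset of $C^0(\Sp)$. Indeed, along a subsequence $P/\|P\|_{L^2}$ converges to a non-constant polynomial, whose critical set has measure zero. One approximates $b$ in $L^1$ by a smooth function supported away from this set, and integrates by parts.

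We have
\[J_\lambda(g)=\int a\,(a\circ g)\,\langle\nabla w,\nabla(w\circ g)\rangle\,\phi'(\lambda w)\,\psi'(\lambda w\circ g)+O(\lambda^{-1})~.\]
Expanding $\phi'$ and $\psi'$ in absolutely convergent Fourier series, we obtain integrals as in \eqref{RL}, with $P=\lambda(kw+l\,w\circ g)$ and $k,l\neq0$. If $k+l\neq0$, then $kw+l\,w\circ g$ stays away from $0$ as $g$ runs over $G$. This follows from comparing $L^2$ norms if $|k|\neq|l|$, and from $\int w^3\neq0$ if $k=l$. So these terms tend to zero.

The remaining terms have $P=l\lambda(w\circ g-w)$. The orbit map of $w$ is an embedding, so $\|P\|_{L^2}\geq c\lambda|g-\Id|$, and (2) follows. If $g=e^{\Omega/\lambda}$, then $P\to l\,\partial_\Omega w$, and summing over $l$ gives the limit in (1). The convergence is smooth, because all the derivatives of $\Omega\mapsto J_\lambda(e^{\Omega/\lambda})$ are locally bounded, uniformly in $\lambda$.

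Finally, $\lambda^2\xi_\phi\to0$ weakly in $L^2$ by \eqref{RL}. Assertion (3) follows from
\[(f',\xi_\phi\circ g)=-\int\big((\Delta f'+(n-1)f')\circ g^{-1}\big)\,\xi_\phi~.\qedhere\]
\end{proof}

We first use one large oscillation to make the stiffness almost zero, without losing convexity.

\begin{proposition}\label{soft}
There is $\delta_0>0$ such that, for every $\e>0$, some smooth pair $f_1,f_2\in W$ with $\|f_i-f\|<\e$ and $A_{1+f_i}\geq\delta_0$ has a minimizer of stiffness less than $\e$.
\end{proposition}

\begin{proof}
Let $E$, $H$ and $t<1$ be the function, the Hessian and the stiffness for the pair $(f,f)$ and its minimizer $\Id$. Let $\beta\geq0$ be smooth, even and $2\pi$-periodic, with mean $1$ and support in $[-1,1]+2\pi\mathbb Z$. Define two profiles by $\phi''=\beta-1$ and $\psi=t\,\phi(\cdot+\pi)$, and set
\[f_1=f+\xi_\phi~,\qquad f_2=f+\xi_\psi~.\]
Then $\|f_i-f\|=O(\lambda^{-1})$. As $\phi''\geq-1$ and $\psi''\geq-1$, Lemma~\ref{phase}(2) and \eqref{hess} give $\delta_0>0$ such that $A_{1+f_i}\geq\delta_0$ for all large $\lambda$.

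The even function $\Theta(s)=\frac t2s^2-\Gamma_{\phi,\psi}(s)+\Gamma_{\phi,\psi}(0)$ satisfies
\[\Theta''(s)=\frac t{2\pi}\int_0^{2\pi}\beta(\tau)\beta(\tau+s+\pi)\,d\tau~.\]
So $\Theta$ is convex, non-negative, and zero near $0$. In particular $\Theta''$ vanishes wherever $\Theta$ does.

Let $E'$ be the function of the pair $(f_1,f_2)$. By Lemma~\ref{osc}, $\lambda^2(E'(e^{\Omega/\lambda})-E(\Id))$ converges, smoothly on compact sets, to
\[F(\Omega)=\tfrac12(H-tq)(\Omega)+\int\Theta(\partial_\Omega w)\,d\sigma+\text{constant}~.\]
The first two terms are non-negative and vanish at $0$. So they vanish at every minimum point of $F$, and at such a point the Hessian of $F$ is the degenerate form $H-tq$.

We have $E(g)-E(\Id)\geq c|g-\Id|^2$ and $E'-E=O(\lambda^{-2})$. So a minimizer of $E'$ can be written $e^{\Omega_\lambda/\lambda}$ with $\Omega_\lambda$ bounded. Along a subsequence, $\Omega_\lambda$ tends to a minimum point of $F$. The Hessian of $E'$ at the minimizer then tends to $H-tq$, and the stiffness tends to zero.
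\end{proof}

\subsection{Splitting of minimizers}

A minimizer of small stiffness can be split in two by a $C^2$-small perturbation. We have to do this at several minimizers at once, and to keep the new minimum values exactly equal.

\begin{proposition}\label{split}
There is $\kappa>0$, depending only on $a$ and $w$, with the following property. Let $\rho,\e>0$. Let $g_1,\dots,g_m$ be distinct minimizers of a smooth pair $f_1,f_2\in W$, whose stiffnesses satisfy $t_1+\dots+t_m\leq\rho^2$. Then there is a smooth pair $f_1',f_2'\in W$, with $\|f'_j-f_j\|_{C^2}\leq\kappa\rho$ for $j=1,2$, which has two distinct minimizers of stiffness less than $\e$ within distance $\e$ of each $g_i$.
\end{proposition}

\begin{proof}
\emph{The perturbation.} Fix a profile $\Gamma=\sum_{k\geq1}\gamma_k\cos ks$ such that $\Gamma(s)=s^2/2$ for $|s|\leq1$ and $\Gamma(s)<s^2/2$ for $|s|>1$. Let $\alpha_k=|\gamma_k|^{1/2}+e^{-k}$ and
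\[\phi(s)=\sum_k\alpha_k\cos ks~,\qquad\psi(s)=\sum_k\frac{2\gamma_k}{k^2\alpha_k}\cos ks~.\]
The coefficients decrease rapidly, so $\phi$ and $\psi$ are profiles, and $\Gamma_{\phi,\psi}=\Gamma$. Let $\nu=\dim G+2$. For $z=(z_{ik})\in(\R^\nu)^m$, set $\psi_i(s)=t_i\psi(s)+\sum_{k=1}^\nu z_{ik}\cos ks$ and
\[f'_1=f_1+\rho\,\xi_\phi~,\qquad f'_2=f_2+\rho^{-1}\sum_{i=1}^m\xi_{\psi_i}\circ g_i^{-1}~.\]
By \eqref{hess}, the required $C^2$ bound holds for all $\lambda\geq1$ as soon as $z$ is small.

\emph{The limit.} Let $E$ and $E'$ be the functions of the two pairs, and let $H_i$ be the Hessian of $E$ at $g_i$. As $E'$ is affine in $z$, we can write
\[\lambda^2\big(E'(g)-\min E\big)=F_\lambda(g)+\langle z,\Phi_\lambda(g)\rangle~,\]
where the maps $\Phi_\lambda:G\to(\R^\nu)^m$ are uniformly bounded. For $\Omega\in\g$, define
\[F^i(\Omega)=\tfrac12H_i(\Omega)-t_i\int\Gamma(\partial_\Omega w)\,d\sigma~,\qquad
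\Phi(\Omega)=\Big(-\frac{k^2\alpha_k}2\int\cos(k\,\partial_\Omega w)\,d\sigma\Big)_{k=1}^\nu~.\]
Let $\Phi^i(\Omega)\in(\R^\nu)^m$ have $\Phi(\Omega)$ in position $i$ and zeros elsewhere. By Lemma~\ref{osc}, every sequence $(g_\lambda)$ in $G$, with $\lambda\to\infty$, has a subsequence of one of the following types.
\begin{itemize}
\item Type $i$, for $1\leq i\leq m$: $g_\lambda=g_ie^{\Omega_\lambda/\lambda}$ with $\Omega_\lambda\to\Omega$. Then $F_\lambda(g_\lambda)\to F^i(\Omega)$ and $\Phi_\lambda(g_\lambda)\to\Phi^i(\Omega)$. In the variable $\Omega$, the convergence is smooth on compact sets.
\item Type $\infty$: $\lambda|g_\lambda-g_i|\to\infty$ for all $i$. Then $\liminf F_\lambda(g_\lambda)\geq0$ and $\Phi_\lambda(g_\lambda)\to0$.
\end{itemize}
The choice of $\Gamma$ gives $F^i\geq\frac12(H_i-t_iq)\geq0$. It also shows that the Hessian of $F^i$ at any of its zeros is $H_i-t_iq$, and that $F^i$ vanishes on a segment $I_i=[-\Omega_i,\Omega_i]$, with $\Omega_i\neq0$ in the kernel of $H_i-t_iq$.

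The set $\Phi(I_i)$ is not contained in an affine hyperplane. Indeed, suppose that the function $s\mapsto\sum_{k=1}^\nu b_k\int\cos(ks\,\partial_{\Omega_i}w)\,d\sigma$ is constant on $[-1,1]$. All the moments $\int(\partial_{\Omega_i}w)^{2l}d\sigma$ are positive, so its Taylor series gives $\sum_kb_kk^{2l}=0$ for all $l\geq1$. Hence all the $b_k$ vanish.

It follows that the convex hull of $\bigcup_i\Phi^i(I_i)$ has non-empty interior in $(\R^\nu)^m$. On the other hand, $\R\cdot\Phi(\g)$ has measure zero in $\R^\nu$, by the choice of $\nu$. So we can fix an interior point $y=(y_1,\dots,y_m)$ of this convex hull such that
\begin{equation}\label{generic}
y_i\notin\R\cdot\Phi(\g)\qquad\text{for all }i~.
\end{equation}

\emph{The choice of $z$.} Let $z_\lambda$ maximize, on the closed unit ball, the function
\[v_\lambda(z)=\min_{g\in G}\big(F_\lambda(g)+\langle z,\Phi_\lambda(g)-y\rangle\big)~.\]
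The description of the types gives $v_\lambda(0)\geq-o(1)$. Testing with $g=g_ie^{\Omega/\lambda}$, $\Omega\in I_i$, and using that $y$ is an interior point, we find $c>0$ such that $v_\lambda(z)\leq-c|z|+o(1)$, uniformly for $|z|\leq1$. Therefore $z_\lambda\to0$ and $v_\lambda(z_\lambda)\to0$.

Take $z=z_\lambda$, and let $M_\lambda$ be the compact set of minimizers of $E'$. For large $\lambda$, $y$ belongs to the convex hull of $\Phi_\lambda(M_\lambda)$. Otherwise some $z'$ would satisfy $\langle z',\Phi_\lambda-y\rangle\geq1$ near $M_\lambda$, and we would have $v_\lambda(z_\lambda+sz')>v_\lambda(z_\lambda)$ for small $s>0$. By Carath\'eodory's theorem, $y$ is a convex combination of points $\Phi_\lambda(g^r_\lambda)$, with $g^r_\lambda\in M_\lambda$ and $0\leq r\leq m\nu$.

Pass to a subsequence along which the coefficients converge and each $(g^r_\lambda)$ has a type. In the limit, $y_i$ is a linear combination of the vectors $\Phi(\Omega^r)$, where the $\Omega^r$ are the limits attached to the sequences of type $i$. By \eqref{generic}, at least two of these $\Omega^r$ are distinct. So for each $i$ we get two distinct minimizers of $E'$ which tend to $g_i$. As $z_\lambda\to0$ and $v_\lambda(z_\lambda)\to0$, each of these $\Omega^r$ is a zero of $F^i$. Hence the Hessians of $E'$ at the two minimizers tend to $H_i-t_iq$, and their stiffnesses tend to zero.
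\end{proof}

\subsection{Proof of Theorem~\ref{metric}}

It remains to prove assertion (1), and we do so for every infinite $G$. Choose the polynomial $h=1+f$, $f\in W_\ell$, $\ell\geq3$, with its class in $U$. Let $0<\delta<\delta_0$ and $\rho_j=2^{-j-1}\delta/\kappa$ for $j\geq0$. Proposition~\ref{soft} gives a pair within $\delta$ of $(f,f)$, with $A_{1+f_i}\geq\delta_0$, and with a minimizer of stiffness at most $\rho_0^2$.

We now apply Proposition~\ref{split} repeatedly. At step $j$ we have a smooth pair and $2^j$ distinct minimizers, with total stiffness at most $\rho_j^2$. Surround them by pairwise disjoint closed balls of $G$ of radius at most $2^{-j}$, each inside the corresponding ball of the previous step. The proposition, with $\rho=\rho_j$ and $\e$ small, gives a new pair with two minimizers in the interior of each ball, and with total stiffness at most $\rho_{j+1}^2$.

As $\sum_j\kappa\rho_j=\delta$, the pairs converge in $C^2$ to a pair $(f_1,f_2)$ with $A_{1+f_i}\geq\delta_0-\delta>0$ and $\|f_i-f\|\leq C\delta$. The associated functions on $G$ converge uniformly, so limits of minimizers are minimizers. Hence the Cantor set defined by the nested balls consists of minimizers of $(f_1,f_2)$.

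Let $\delta$ be small. By Fact~\ref{free}, the projections of $f_1$ and $f_2$ to $W_\ell$ have trivial stabilizers, hence so do $f_1$ and $f_2$. By Lemma~\ref{distinct}, the classes of $1+f_1$ and $1+f_2$ are joined by continuum many shortest paths. These paths stay within $O(\delta)$ of the class of $h$, hence in $U$. This proves Theorem~\ref{metric} and the metric part of Theorem~\ref{general}.

\section{The topology of the space of shapes}

We will use the following two theorems.

\begin{theorem}[Toru\'nczyk \cite{To}]\label{tor}
A compact metric absolute retract $Y$ is homeomorphic to $\cube$ if, for every $m$, any two continuous maps $[0,1]^m\to Y$ can be uniformly approximated by continuous maps with disjoint images.
\end{theorem}

\begin{theorem}[Oliver's transfer, see \cite{LMM}]\label{transfer}
Let $N$ be a closed subgroup of a compact Lie group $G$, and let $\Sigma$ have the $G$-homotopy type of a $G$-CW complex. Let $\pi:\Sigma/N\to\Sigma/G$ be the projection. For every abelian group $R$, there is a homomorphism $\tau:H^*(\Sigma/N;R)\to H^*(\Sigma/G;R)$ such that $\tau\circ\pi^*$ is the multiplication by the Euler characteristic $\chi(G/N)$.
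\end{theorem}

We also use that a compact smooth $G$-manifold is a finite $G$-CW complex whose orbit space is a polyhedron \cite{Il}.

\subsection{Punctured neighborhoods of the ball}\label{punct}

Assume that $n\geq3$ or that $G$ is finite. Let $\Sigma_\ell$ be the unit sphere of $W_\ell$.

\begin{fact}\label{power}
If $p$ is a non-constant polynomial on $\Sp$, then $p^{\ell+1}$ has a non-zero harmonic component of degree greater than $\ell$.
\end{fact}

\begin{proof}
On some great circle, $p$ is a non-constant trigonometric polynomial. On this circle $p^{\ell+1}$ has degree at least $\ell+1$.
\end{proof}

\begin{proposition}\label{null}
Every continuous map from a sphere to $\Sigma_\ell/G$ is null-homotopic in $\Sigma_{\ell'}/G$ for some $\ell'\geq\ell$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the mapping telescope of the inclusions $\Sigma_\ell\subset\Sigma_{\ell+1}$. It has the $G$-homotopy type of a $G$-CW complex. It suffices to show that $\Sigma/G$ is weakly contractible.

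Let $\mathbb T$ be a maximal torus of the identity component $G_0$, and let $N$ be its normalizer in $G$. Maximal tori are conjugate, so $G=G_0N$. Thus $G/N$ is the quotient of $G_0/\mathbb T$ by the free action of the Weyl group. The order of this group is $\chi(G_0/\mathbb T)$, so $\chi(G/N)=1$.

Each orbit in $\Sp$ of the group generated by $N$ and $-\Id$ is a finite disjoint union of $\mathbb T$-orbits. These are tori, and they are points if $G$ is finite. By our assumption, this group is not transitive. Invariant polynomials separate orbits, so there is a non-constant even $N$-invariant polynomial. By Fact~\ref{power}, there are non-zero $N$-invariant harmonics of arbitrarily large even degree. So for every $\ell$, some $\Sigma_{\ell'}$ contains an $N$-fixed point orthogonal to $W_\ell$. Moving along great circles towards this point contracts $\Sigma_\ell$ in $\Sigma_{\ell'}$, in an $N$-equivariant way. Hence $\Sigma/N$ is weakly contractible. By Theorem~\ref{transfer}, $\Sigma/G$ has the cohomology of a point for all coefficients, so it is acyclic.

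A loop in $\Sigma_\ell/G$ lifts to a path in $\Sigma_\ell$ \cite[II.6]{Bre}, from a point $x$ to a point $g_0kx$ with $g_0\in G_0$ and $k\in N$. We can continue this path inside the orbit of $x$ until it reaches $kx$. It then projects to a loop in $\Sigma/N$, which is null-homotopic. So $\Sigma/G$ is simply connected, and the Hurewicz theorem concludes.
\end{proof}

For $r>0$, let $B_r=\{h\in X~|~\|h-1\|_\infty<r\}$.

\begin{lemma}\label{punctured}
The space $(B_r\setminus\{1\})/G$ is weakly contractible.
\end{lemma}

\begin{proof}
Consider a continuous map from a sphere to this space. Its image is the projection of a compact subset $K$ of $B_r\setminus\{1\}$. If the map $T$ of Fact~\ref{smooth} is close enough to the identity, the linear homotopy from the identity to $T$ keeps $K$ inside $B_r\setminus\{1\}$. For every small $s>0$, we can then push $T(K)$ radially into $1+s\Sigma_\ell$. Both homotopies are equivariant. In the quotient we obtain a map to $\Sigma_\ell/G$ which does not depend on $s$. By Proposition~\ref{null}, it is null-homotopic in some $\Sigma_{\ell'}/G$. As $W_{\ell'}$ is finite dimensional, $1+s\Sigma_{\ell'}$ is contained in $B_r\setminus\{1\}$ when $s$ is small enough.
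\end{proof}

\subsection{Proof of Theorems~\ref{topo} and \ref{general}}\label{prooftopo}

Assume first that $n\geq3$ or that $G$ is finite. We endow $X/G$ with the quotient of the uniform distance, and denote by $o$ the class of the ball.

That $X/G$ is an absolute retract is a case of known results on orbit spaces, see \cite{An2}. Here is a short argument. The set $X_\ell=X\cap(1+W_\ell)$ is a compact convex invariant neighborhood of $1$ in $1+W_\ell$. So $X_\ell/G$ is the cone over $\Sigma_\ell/G$, hence a polyhedron. By Fact~\ref{smooth}, the identity of $X/G$ is homotopic, by arbitrarily small homotopies, to maps which factor through such polyhedra. By Hanner's domination criterion \cite{Ha}, a compact metric space with this property is an absolute neighborhood retract. As $X/G$ contracts to $o$, it is an absolute retract.

Let $\alpha_1,\alpha_2:[0,1]^m\to X/G$ be continuous. We first move them off $o$. Given $r>0$, triangulate the cube so finely that $\alpha_1$ maps every closed simplex meeting $\alpha_1^{-1}(o)$ into $B_r/G$. Let $P$ be the union of these simplices, and $P'$ the union of the others. By Lemma~\ref{punctured}, the restriction of $\alpha_1$ to $P\cap P'$ extends to a map $P\to(B_r\setminus\{1\})/G$. This changes $\alpha_1$ by at most $2r$. We do the same for $\alpha_2$, and may now assume that both images are at distance at least $\delta>0$ from $o$.

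Take $T$ and $\ell$ as in Fact~\ref{smooth}, with $\e<\delta$. Let $\Pi_{>\ell}$ be the projection onto the harmonics of degree greater than $\ell$, and set
\[T'h=Th+s\,\Pi_{>\ell}\big((Th)^{\ell+1}\big)~.\]
The set $T(X)$ is a compact family of polynomials of degree at most $\ell$, with $A_{Th}\geq\eta$. So for small $s>0$, $T'$ is a continuous equivariant map from $X$ to $X$, within $2\e$ of the identity. If $\|h-1\|_\infty\geq\delta$, then $Th$ is not constant, and $T'h\notin X_\ell$ by Fact~\ref{power}. Hence $T\circ\alpha_1$ takes its values in $X_\ell/G$, and $T'\circ\alpha_2$ in the complement. By Theorem~\ref{tor}, $X/G$ is homeomorphic to $\cube$.

Assume now that $n=2$ and that $G$ is infinite, so $G=SO(2)$ or $O(2)$. Recall that $\cube$ is homogeneous, and that the complement of a point in $\cube$ is contractible. By the case of the trivial group, $X\setminus\{1\}$ is contractible. The group $G$ acts on it with finite stabilizers. So the rational \v Cech cohomology of $(X/G)\setminus\{o\}$ is that of the Borel construction, that is, $H^*(BG;\mathbb Q)$. It is non-zero in degree $4$. Hence $X/G$ is not a Hilbert cube.

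This completes the proof of Theorem~\ref{general}. Theorem~\ref{topo} is the case $G=O(n)$, for which the segments form a single orbit.

\subsection{Proof of Corollary~\ref{cor}}

By \cite[Theorem~1.1]{Be1}, the space in (1) is homeomorphic to the space of congruence classes of convex bodies of dimension $2$ or $3$ in $\R^3$. This is $\shape^{3*}\times(0,\infty)$. By Theorem~\ref{topo}, it is homeomorphic to $(\cube\setminus\{\mathrm{point}\})\times\R$, a connected Hilbert cube manifold. Such a manifold is homogeneous.

For (2), let $X'$ be the compact convex set of even functions in $X$ with no component of degree $2$. Sections~\ref{punct} and \ref{prooftopo} apply to $X'$, with $W_\ell$ replaced by the span of the harmonics of even degrees between $4$ and $\ell$. Indeed, $T$ and $T'$ preserve $X'$, and the invariant harmonics in Proposition~\ref{null} have large even degree. So $X'/O(n)$ is a Hilbert cube for $n\geq3$.

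We identify it with $BM(n)$ by means of the minimal mean width position of Giannopoulos and Milman \cite{GM}. Let us recall the argument. Let $h$ be the support function of a body $K=-K$ which is not a point, and let $p=Dh\in K$, which is defined almost everywhere. For a traceless symmetric matrix $S$, the divergence theorem gives $\int\langle p,Su\rangle=(n+1)\int h\,\langle Su,u\rangle$. So $h$ has no component of degree $2$ if and only if
\begin{equation}\label{iso}
\int\langle p,Su\rangle=\frac{\tr S}n\int h\qquad\text{for every symmetric }S~.
\end{equation}
Taking $S=v\otimes v$ shows that such a body is not contained in $v^\perp$, so it is the unit ball of a norm. Conversely, the mean width attains its minimum on the $SL_n(\R)$-orbit of any unit ball, and \eqref{iso} is the first order condition at this minimum.

Finally, suppose that $K$ satisfies \eqref{iso}, and let $S\neq\Id$ be symmetric and positive definite, with determinant $1$. Then
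\[\int h(Su)\geq\int\langle p,Su\rangle=\frac{\tr S}n\int h>\int h~.\]
So $SK$ has greater mean width than $K$. Exchanging the roles of $K$ and $SK$, we see that $SK$ cannot satisfy \eqref{iso}. By the polar decomposition, two linearly equivalent elements of $X'$ are therefore in the same $O(n)$-orbit. So the natural continuous map $X'/O(n)\to BM(n)$ is bijective, and by compactness it is a homeomorphism. The corollary is proved.

\bigbreak

The number of shortest paths in Theorem~\ref{metric} is the largest possible cardinal, but the family that we construct is a Cantor set. We do not know the answer to the following.

\begin{question}
Does every non-empty open subset of $\shape^{n*}$ contain two points joined by a non-constant continuous one-parameter family of shortest paths?
\end{question}

\end{document}
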